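\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\newcommand{\hvol}{\widehat{\vol}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title{Finiteness and algebraic degeneration of K\"ahler-Ricci solitons}
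\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complete shrinking K\"ahler-Ricci solitons of a given
dimension, compact or not, fall into finitely many algebraic families
and finitely many symplectic types, and that their Gromov-Hausdorff
limits are flat limits in a multigraded Hilbert scheme. A corresponding
compactness theorem is obtained for singular K-semistable Fano
fibrations. It contains the boundedness conjecture of Sun and Zhang.
\end{abstract}

\maketitle

\section{Introduction}

Limits of shrinking K\"ahler-Ricci solitons are by now well understood
as metric spaces; see \cite{TZ, PSS, GPSS, LLW, Zh, HZ}.

Tian and Zhang \cite{TZ} proved that compact solitons with bounded
volume and Futaki invariant subconverge to a space which is smooth away
from codimension 4. In \cite{PSS} the limit was shown to be a $\Q$-Fano
variety, and in \cite{GPSS} the bound on the Futaki invariant was
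removed. The compact case is governed by the boundedness of Fano
manifolds \cite{KMM}.

A noncompact soliton is a polarized Fano fibration by Sun and Zhang
\cite{SZ}, and it is K-polystable by Esparza and Zhang \cite{EZ}.
Recently J.~Zhang \cite{Zh} bounded the entropy in terms of the
dimension, so that the compactness theorem of \cite{LLW} applies to
every sequence of complete solitons. The limit is again a polarized
Fano fibration by Hallgren and Zhang \cite{HZ}, and the scalar curvature
is uniformly bounded by \cite{LZ}. These results leave open whether
there are only finitely many families of solitons, and how the limit
variety is related algebraically to the sequence.

We answer both questions. Throughout, $n\geq2$ is the complex dimension,
and a \emph{shrinker} is a complete K\"ahler manifold $(M,g)$, with
K\"ahler form $\omega$, together with a function $u$ such that
\begin{equation}\label{soliton}
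R_{i\bar j}+\nabla_i\nabla_{\bar j}u=g_{i\bar j},\qquad
\nabla_i\nabla_ju=0,\qquad \triangle u-|\nabla u|^2+u=0.
\end{equation}
The last equation normalizes $u$. The soliton vector field $\xi$
generates a torus.

A \emph{polarized Fano fibration} $(X,\xi)$ is a klt variety $X$,
projective over the affine variety $\Spec\mathcal O(X)$ with $-K_X$
ample, together with an effective action of an algebraic torus $T$ and
a vector $\xi\in\Lie T$ which has positive weight on every nonconstant
eigenfunction. Here $\Lie T$ is the real span of the cocharacters, and
$T$ is generated by $\xi$ unless stated otherwise. The anticanonical
ring and its Hilbert function are
$$R(X)=\bigoplus_{m\geq0}H^0(X,-mK_X)=\bigoplus_{m,\alpha}R_{m,\alpha},
\qquad h(m,\alpha)=\dim R_{m,\alpha},$$
where $\alpha$ runs over the characters of $T$. We say that
$(X_i,\xi_i)$ \emph{converges algebraically} to $(X,\xi)$ if all have
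the same data $(T,\xi,h)$ and their anticanonical rings are equivariant
quotients of one polynomial ring by ideals which converge in each weight
space. This is convergence in a multigraded Hilbert scheme.

\begin{theorem}\label{t1}
Fix the dimension $n$.

{\rm(1)} The shrinkers, with their soliton vector fields, are fibers of
finitely many smooth quasi-projective families. There are finitely many
triples $(M^a,\omega^a,u^a)$ such that every shrinker $(M,\omega,u)$ is
symplectomorphic to one of them by a map taking $u$ to $u^a$. In
particular, there are only finitely many diffeomorphism types, values of
the entropy, and volume functions $r\mapsto\Vol\{u\leq r\}$.

{\rm(2)} Any sequence of shrinkers $(M_i,g_i)$, pointed at minima of the
potentials, has a subsequence which converges to one space $Y$ in two
senses: in the pointed Gromov-Hausdorff topology, smoothly off a closed
set of codimension at least 4, and algebraically.
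\end{theorem}

The algebraic statements do not need smoothness. Let $W(X,\xi)$ be the
weighted volume, recalled in \S2.2. For a shrinker of entropy $\mu$ it
equals $e^{\mu+n}$.

\begin{theorem}\label{t2}
A sequence $(X_i,\xi_i)$ of $n$-dimensional K-semistable polarized Fano
fibrations has a subsequence converging algebraically to a K-semistable
polarized Fano fibration if and only if $\limsup W(X_i,\xi_i)>0$.
Moreover:

{\rm(1)} for each $\epsilon>0$, the K-semistable ones with
$W\geq\epsilon$ form a bounded family, with finitely many data
$(T,\xi,h)$;

{\rm(2)} K-semistability is Zariski open in families;

{\rm(3)} a K-semistable family over a punctured curve extends, after a
finite base change, with a K-semistable central fiber.
\end{theorem}

A few comments are in order.

\begin{remark}
The metric convergence in Theorem \ref{t1}(2) is due to
\cite{LLW, Zh}, and the variety structure on $Y$ to \cite{HZ}. The
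algebraic convergence is new for noncompact shrinkers. It rules out a
loss at infinity. For example, $\mathcal O(Y)$ and $\mathcal O(M_i)$
have the same weights with the same multiplicities.
\end{remark}

\begin{remark}
Theorem \ref{t2}(1) was conjectured in \cite[\S6.3]{SZ}; see also
\cite[Conjecture 3.4]{Od2}. The bound on $W$ is not automatic, since
$\C^n/\Gamma$ has $W=e^n/|\Gamma|$ for finite $\Gamma\subset SU(n)$. For
compact $X$, boundedness and openness are in \cite{BLXZ}. For affine
$X$, boundedness is in \cite{XZ3} and properness in \cite{Od1}. The
stable degeneration theorem for Fano fibrations was proved in
\cite{HMQWZ}; we do not use it.
\end{remark}

\begin{remark}
The main idea is that the local volume of the anticanonical cone over
$X\times\PP^k$ computes the minimal weighted volume of $X$ up to an
error which tends to zero uniformly in $X$. We can then apply the
boundedness theorem of Xu and Zhuang \cite{XZ3}, and the resulting
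finiteness removes the error. The cone construction goes back to
\cite{Li}. The factor $\PP^k$ was used for compact solitons by
Apostolov, Lahdili and Legendre \cite{ALL}.
\end{remark}

The two volumes are compared in \S2. Theorem \ref{t1} and Theorem
\ref{t2}(1) are proved in \S3. The rest of Theorem \ref{t2} is proved
in \S4.

\section{Preliminaries about Fano fibrations}

\subsection{Some basic results}

A \emph{cone} is a finitely generated domain with an effective torus
action which has a \emph{Reeb vector}, that is, a vector with positive
weight on every nonconstant eigenvector. Let $\hT=T\times\C^*$, where
the generator $\eta$ of $\C^*$ has weight $m$ on $R_m$. Then $R(X)$ is a
cone, since $\xi+a\eta$ is a Reeb vector for large $a$.

The canonical module of a Gorenstein cone has a homogeneous generator
$\Omega$, unique up to scalars. By local duality, the Hilbert function
of a Cohen-Macaulay cone determines that of its canonical module. So it
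determines the weight of $\Omega$. Also, a Cohen-Macaulay cone with the
Hilbert function of a Gorenstein cone is Gorenstein: an element of the
right weight in the canonical module spans a free submodule with the
full Hilbert function.

\begin{lemma}\label{ring}
A $\hT$-cone $R$ with $R_m=0$ for $m<0$ is the anticanonical ring of a
polarized Fano fibration if and only if

{\rm(a)} it is klt and Gorenstein, and $\Omega$ has weight
$(m,\alpha)=(1,0)$;

{\rm(b)} no prime divisor of $\Spec R$ has a nontrivial finite generic
stabilizer in $\C^*$.
\end{lemma}
\begin{proof}
Let $R=R(X)$. The map
$\widetilde C=\Spec_X\bigoplus\mathcal O(-mK_X)\to\Spec R$ is proper and
birational. Locally $\widetilde C$ is a quotient, \'etale in codimension
one, of the product of $\C$ with an index one cover of $X$. So it is
klt. Over $X_{\rm reg}$ it is the total space of $K_X$, and the
differential of the tautological form is a nowhere zero form of weight
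$(1,0)$. This gives (a) and (b).

Conversely, let $X=\Proj R$ and $C^\circ=\Spec R\setminus V(R_+)$. By
(b), $C^\circ\to X$ is a $\C^*$-torsor outside codimension two.
Contracting $\Omega$ with $\eta$ identifies this torsor
$T$-equivariantly with $K_X$ minus its zero section. Hence $R=R(X)$ by
normality, and $-K_X$ is ample. For divisible $r$, the quotient of
$C^\circ$ by the $r$-th roots of unity is klt and is a $\C^*$-bundle
over $X$. So $X$ is klt.
\end{proof}

A \emph{family} over $B$ is a flat, finitely generated, $\hT$-graded
$\mathcal O_B$-algebra $\mathcal R$ whose fibers are cones.

\begin{lemma}\label{family}
Suppose $B$ is connected and all fibers of $\mathcal R$ are klt. If one
fiber is an anticanonical ring, then so is every fiber.
\end{lemma}
\begin{proof}
Condition (a) depends only on $h$. For (b) we may take $B$ to be a
smooth curve. The map $\Spec\mathcal R\to B$ is smooth at the general
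point of any divisor in a fiber. Near such a point, the fixed locus of
any closed subgroup of $\C^*$ is smooth over $B$. So a prime divisor of
a fiber with nontrivial generic stabilizer lies in a horizontal prime
divisor with the same generic stabilizer. This divisor is
$\hT$-invariant, so it contains all the vertices and meets every fiber.
By the same smoothness, each component of each of its fibers has that
generic stabilizer too.
\end{proof}

Over a smooth curve, such families are the same as $\Q$-Gorenstein
families $\mathcal X$ of polarized Fano fibrations. In one direction,
apply the proof of Lemma \ref{ring} to the total space. In the other,
$\mathcal O(-mK_{\mathcal X})$ is Cohen-Macaulay
\cite[Corollary 5.25]{KM} and has no $H^1$ by Kawamata-Viehweg
vanishing, so the anticanonical ring commutes with restriction to
fibers.

Let $P_m=H^0(\PP^k,-mK_{\PP^k})$. Then
$R(X\times\PP^k)=\bigoplus R_m\otimes P_m$, and $G=\hT\times SL_{k+1}$
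acts on it.

\begin{lemma}\label{product}
A $G$-equivariant family over a smooth curve, with general fibers
$R(X_b\times\PP^k)$ and klt special fiber, comes from a family of
anticanonical rings $R(X_b)$ by taking the product with $\PP^k$.
\end{lemma}
\begin{proof}
The degree $m$ part is $\mathcal R_m\otimes P_m$, where $\mathcal R$ is
the algebra of highest weight vectors. Since $P_{m+l}$ occurs once in
$P_m\otimes P_l$, the multiplication is the Segre product. So the
$\Proj$ of the special fiber is $X_0\times\PP^k$, where $X_0$ is the
$\Proj$ of the special fiber of $\mathcal R$. By Lemma \ref{family} the
special fiber is $R(X_0\times\PP^k)$, and its highest weight vectors
form $R(X_0)$.
\end{proof}

Let $E$ be a finite dimensional $G$-module whose weights are positive on
some vector of $\Lie\hT$. The $G$-invariant ideals of $\Sym E$ with a
given Hilbert function form a projective scheme $\HH$, closed in a
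finite product of Grassmannians of weight spaces \cite{HS}. The
reductive group $L=GL(E)^G$ acts on it linearly. The points which define
Gorenstein klt cones form an open set \cite{El}.

A real grading $\zeta$ of $E$ commuting with $G$ gives a flow
$\varphi_t$ in $L$. We choose the sign so that $\varphi_tI$ tends to the
ideal of lowest degree parts of $I$ as $t\to+\infty$, and to the ideal
of highest degree parts as $t\to-\infty$. Each limit is determined by a
face of a weight polytope. It is therefore unchanged if $\zeta$ is
replaced by a nearby vector in the Lie algebra of the torus that $\zeta$
generates. In particular, it is the special fiber of an equivariant
family over $\C$.

\subsection{The weighted volume}

The Reeb cone of $X$ consists of the $\zeta\in\Lie T$ which are positive
on nonconstant eigenfunctions. For such $\zeta$ put
$$\nu_\zeta=\lim_{m\to\infty}m^{-n}\sum_\alpha h(m,\alpha)\,
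\delta_{\langle\alpha,\zeta\rangle/m}.$$
By the theory of Newton-Okounkov bodies \cite{KK}, $\nu_\zeta$ is the
image of Lebesgue measure on an $n$-dimensional closed convex subset of
$\mathbb R^n$ under a proper affine function. The set is bounded exactly
when $X$ is compact. The minimum $x_0$ of the support is the infimum of
the numbers $\langle\alpha,\zeta\rangle/m$ with $h(m,\alpha)\neq0$.

For an integer $N\geq n+1$, let $g_N(x)=(1+x/N)^{-N}$ if $x>-N$, and
$g_N(x)=+\infty$ otherwise. These functions decrease to $e^{-x}$. Define
$$W(X,\zeta)=\int e^{-x}d\nu_\zeta,\qquad
W_N(X,\zeta)=\int g_N\,d\nu_\zeta.$$
The function $W$ is smooth and strictly convex on the Reeb cone. Since
$N>n$, the number $W_N(X,\zeta)$ is finite exactly when $x_0>-N$, that
is, when $\zeta+N\eta$ is a Reeb vector of $R(X)$.

A \emph{special test configuration} is a $\hT$-invariant decreasing
$\mathbb Z$-filtration of $R(X)$ whose Rees algebra is a family over
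$\C$ with klt special fiber $R(X')$. Let $\theta$ be the induced grading
of $R(X')$, shifted by a multiple of $\eta$ so that $\Omega$ has weight
zero. Following \cite[\S5]{SZ}, $(X,\xi)$ is \emph{K-semistable} if
$\frac d{dt}W(X',\xi+t\theta)\geq0$ at $t=0$ for all special test
configurations.

Let $\mathcal D(X)$ be the set of all pairs $(X',\zeta)$ so obtained,
where $\zeta=\zeta_0+t\theta$ lies in the Reeb cone of $X'$, with
$\zeta_0\in\Lie T$ and $t\geq0$. Put
$w_\infty(X)=\inf_{\mathcal D(X)}W(X',\zeta)$. Then
\begin{equation}\label{kss}
(X,\xi)\text{ is K-semistable}\iff w_\infty(X)=W(X,\xi).
\end{equation}
Indeed, in the semistable case the product configurations show that the
derivative of $W$ at $\xi$ vanishes along $\Lie T$, and convexity gives
$W(X',\zeta)\geq W(X,\xi)$. The converse is immediate.

\begin{lemma}\label{compare}
There are finite constants $\epsilon_N=\epsilon_N(n)$, $N\geq n+1$,
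tending to zero, with the following property. For any $X$ and any
$\zeta$ in its Reeb cone there is $t\geq0$, with $t\zeta$ in the Reeb
cone, such that $W_N(X,t\zeta)\leq(1+\epsilon_N)W(X,\zeta)$ for all $N$.
\end{lemma}
\begin{proof}
Assume $\zeta\neq0$. The vector $\zeta-x_0\eta$ is nonzero and has
nonnegative weights on $R(X)$. It defines a valuation with log
discrepancy $-x_0$, so $x_0<0$. Hence $W(t\zeta)\to\infty$ as
$t\to\infty$. The same holds as $t\to0$ if $X$ is noncompact. Choose $t$
minimizing $W(t\zeta)$. If $t=0$, then $W_N(0)=W(0)$ and we are done.
Otherwise rescale so that $t=1$. Then $\int xe^{-x}d\nu_\zeta=0$.

Let $\Phi(x)=\nu_\zeta((-\infty,x])$. By the Brunn-Minkowski inequality,
$\Phi^{1/n}$ is concave on $[x_0,\infty)$, and it vanishes at $x_0$.
Thus $(x-x_0)\Phi'\leq n\Phi$, and
$$-x_0W=\int(x-x_0)e^{-x}\Phi'dx\leq n\int e^{-x}\Phi\,dx=nW.$$
So $x_0\geq-n$. Concavity also gives
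$\Phi(x)\leq\Phi(1)\max(1,x)^n\leq eW\max(1,x)^n$. Integrating by parts,
$W_N-W\leq\epsilon_NW$ with
$$\epsilon_N=e\int_{-n}^\infty|g_N'(x)+e^{-x}|\max(1,x)^ndx.$$
This is finite for $N\geq n+1$ and tends to zero by dominated
convergence.
\end{proof}

\subsection{The normalized volume}

Let $R$ be a $d$-dimensional Gorenstein klt cone. For a valuation $v$
centered at the vertex, let $A(v)$ be its log discrepancy, and put
$$\vol(v)=\lim_{\lambda\to\infty}\frac{d!}{\lambda^d}\dim R/\{v\geq\lambda\},
\qquad \hvol(v)=A(v)^d\vol(v).$$
The infimum of $\hvol(v)$ is the local volume $\hvol(R)>0$. A vector
$\zeta$ with nonnegative weights defines a valuation $\wt_\zeta$, and
$A(\wt_\zeta)$ is the $\zeta$-weight of $\Omega$. We use the following
known results.

\begin{theorem}\label{known}
{\rm(a)} \cite[\S2]{LX2} If $\gr_vR$ is finitely generated and klt, with
induced Reeb vector $\zeta$, then $v$ and $\wt_\zeta$ have the same log
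discrepancy and the same volume.

{\rm(b)} \cite{Bl, LX2, Xu, XZ1, XZ2} The function $\hvol$ has a
minimizer $v$, unique up to scaling. The ring $\gr_vR$ is finitely
generated and klt, and its minimizer is $\wt_\zeta$ for the induced Reeb
vector $\zeta$.

{\rm(c)} \cite[Theorem 1.4]{XZ3} Fix $d,\epsilon,\Lambda$. The pairs
$(R,\zeta)$ with $\hvol(R)\geq\epsilon$ and
$\hvol(\wt_\zeta)\leq\Lambda\hvol(R)$ are fibers of finitely many flat
families of cones over bases of finite type, with $\zeta$ in the Lie
algebra of the torus acting on the family.

{\rm(d)} \cite{BL}, \cite[Theorem 1.2]{XZ3} The local volume is Zariski
lower semicontinuous in families, and in each dimension its values
accumulate only at $0$.

{\rm(e)} \cite[Theorem B.1]{Bl} If $\mathfrak b_\bullet$ is a graded
sequence of ideals with finite log canonical threshold, then some
valuation $v$ satisfies
$\lct(\mathfrak b_\bullet)=A(v)/v(\mathfrak b_\bullet)$.
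\end{theorem}

We call $\gr_vR$ in (b) the \emph{stable degeneration} of $R$. If $G$
acts on $R$, then $v$ is $G$-invariant by uniqueness. Take for $E$ a
large finite sum of weight spaces of $R$, and split the filtration on
$E$ equivariantly. Then $\gr_vR$ is a limit $\lim_{t\to+\infty}\varphi_tI$
as in \S2.1.

\subsection{Bound the local volume in terms of $W$}

Let $N=n+k+1$ with $k\geq0$. Since $\dim P_m\sim(k+1)^km^k/k!$, counting
the elements of weight less than $\lambda$ in $R(X\times\PP^k)$ gives
\begin{equation}\label{count}
\hvol(\wt_{\zeta+N\eta})=c_NW_N(X,\zeta),\qquad
c_N=\frac{(N-1)!\,(k+1)^k}{k!}.
\end{equation}
Define $w_N(X)=c_N^{-1}\hvol(R(X\times\PP^k))$.

\begin{lemma}\label{key}
The numbers $w_N(X)$ are nonincreasing in $N$, and
\begin{equation}\label{sandwich}
w_\infty(X)\leq w_N(X)\leq(1+\epsilon_N)w_\infty(X).
\end{equation}
Moreover, there is a polarized Fano fibration $(X_N,\zeta_N)$ with
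$$w_N(X)=w_N(X_N)=W_N(X_N,\zeta_N).$$
\end{lemma}
\begin{proof}
Let $(X',\zeta_0+t\theta)\in\mathcal D(X)$ have finite $W_N$. To an
element $f$ of weight $(m,\alpha)$ in $R(X\times\PP^k)$ assign the value
$\langle\alpha,\zeta_0\rangle+Nm+t\theta(f)$, where $\theta(f)$ is the
$\theta$-weight of its initial term. This defines a valuation centered
at the vertex. By Theorem \ref{known}(a) and (\ref{count}), its
normalized volume is $c_NW_N(X',\zeta_0+t\theta)$. Hence
$w_N(X)\leq\inf_{\mathcal D(X)}W_N$.

By Lemma \ref{product}, the stable degeneration of $R(X\times\PP^k)$ has
the form $R(X_N\times\PP^k)$. Its Reeb vector commutes with $G$. So,
scaled to have log discrepancy $N$, it has the form $\zeta_N+N\eta$.
This proves the last assertion. Nearby rational vectors come from
special test configurations with special fiber $X_N$, by \S2.1. Thus
$w_N(X)=\inf_{\mathcal D(X)}W_N$. The other assertions now follow from
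the monotonicity of $g_N$ and Lemma \ref{compare}.
\end{proof}

In particular, $w_\infty=\lim w_N$ does not depend on the torus.

\section{Proof of Theorem \ref{t1}}

\subsection{Boundedness}

\begin{proposition}\label{types}
Fix $n,\epsilon,\Lambda$. Consider all $(X,T)$ such that
$w_{n+1}(X)\geq\epsilon$ and $W_{n+1}(X,\zeta)\leq\Lambda w_{n+1}(X)$
for some $\zeta$ in the Reeb cone. Then $T$ can be enlarged to a torus
$T'$ acting on $X$ so that only finitely many pairs $(T',h)$ occur, and
$R(X)$ is generated by the weight spaces in a fixed finite set.
\end{proposition}
\begin{proof}
After doubling $\Lambda$, we may perturb $\zeta+(n+1)\eta$ so that it
generates $\hT$. By (\ref{count}) with $k=0$ and Theorem \ref{known}(c),
$R(X)$ is a fiber of one of finitely many families, whose torus $T''$
contains $\hT$. A family over a connected base has a single Hilbert
function and is generated in finitely many weights.

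It remains to recover $X$ from its cone, that is, to bound $\eta$. Let
$\chi$ be the $T''$-weight of $\Omega$. As the cone is klt, $\chi$ is
positive on every nonzero vector of the closed Reeb cone. The slice
$\{\chi=1\}$ of that cone is therefore compact, and $\eta$ is a lattice
point in it. So there are finitely many possibilities for $\eta$. For
each of them $T''=T'\times\C^*$, where $T'=\ker\chi$ contains $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(1)]
Let $(X,\xi)$ be K-semistable with $W(X,\xi)\geq\epsilon$. By
(\ref{kss}) and (\ref{sandwich}), $w_{n+1}(X)\geq W(X,\xi)$. By Lemma
\ref{compare}, Proposition \ref{types} applies with
$\Lambda=1+\epsilon_{n+1}$. The product configurations given by $T'$
show that $\xi$ is a critical point of the strictly convex function $W$
on the Reeb cone of $T'$. Hence $(T',h)$ determines $\xi$, and with it
$T$.
\end{proof}

Now let $(M,g,u)$ be a shrinker. By \cite{SZ}, it is a polarized Fano
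fibration with
$$W(M,\xi)=(2\pi)^{-n}\int_Me^{-u}\frac{\omega^n}{n!}=e^{\mu+n}.$$
Our convention is that a section of weight $\alpha$ satisfies
$\mathcal L_Vs=\langle\alpha,\xi\rangle s$, where $V=\nabla^{1,0}u$. The
pair $(M,\xi)$ is K-semistable by \cite[Theorem 1.3]{EZ}, or by
\cite{BW} if $M$ is compact. By \cite[Theorem 0.1]{Zh},
$W(M,\xi)\geq\epsilon(n)>0$.

So the rings $R(M)$ are points of finitely many Hilbert schemes, each
with a fixed $\xi$. In each of these, the anticanonical rings of smooth
varieties form a constructible set. Stratify it by smooth connected
varieties $B$. We obtain finitely many smooth families $\mathcal X\to B$
which contain all shrinkers.

\subsection{The symplectic type}

\begin{claim}\label{symp}
Two shrinkers in the same family $\mathcal X\to B$ are symplectomorphic
by a map which matches their potentials.
\end{claim}
\begin{proof}
The generators give a closed equivariant embedding
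$\mathcal X\subset B\times\C^a\times\PP^b$ with $\mathcal O(1)=-rK$ on
the fibers. Let
$\omega_0=\sqrt{-1}\partial\bar\partial|z|^2+r^{-1}\omega_{FS}$. The
Hamiltonian $u_0$ of $\xi$ is proper and bounded below on
$\C^a\times\PP^b$, because $\xi$ has positive weights on $\C^a$.
Symplectic parallel transport along a path in $B$ preserves $u_0$, since
$\xi$ is vertical. It is therefore complete, and it identifies the
fibers together with $\omega_0$ and $u_0$.

On a fiber $M$ carrying a shrinker, $\omega$ and $\omega_0$ are
curvature forms of invariant metrics on $-K_M$. So
$\omega-\omega_0=d\beta$ with $\beta$ invariant. With the convention
$\iota_\xi\omega=-du$, we have $u-u_0=\beta(\xi)$ after adding a
constant to $u_0$. Let $\omega_t$ and $u_t$ be the linear
interpolations, and define $Z_t$ by $\iota_{Z_t}\omega_t=-\beta$. Then
$\partial_tu_t+Z_tu_t=0$. Since $u$ is also proper and bounded below
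\cite{CZ}, the Moser flow of $Z_t$ exists for $0\leq t\leq1$. It
identifies $(\omega_0,u_0)$ with $(\omega,u)$.

We have matched the two potentials up to a constant. At a minimum point,
(\ref{soliton}) gives $u=-\triangle u$, which is minus the sum of the
weights of $\xi$ on the tangent space. These weights are symplectic
invariants, so the constant is zero.
\end{proof}

This proves Theorem \ref{t1}(1).

\subsection{The anticanonical ring of the limit}

Let $(M_i,g_i,u_i)$ be a sequence of shrinkers. Passing to a
subsequence, we may assume that all have the same $(T,\xi,h)$. By
\cite{LLW}, a further subsequence converges to a space $Y$ whose
singular set is closed and has Minkowski codimension at least 4. The
metrics, complex structures and potentials converge smoothly on
$Y_{\rm reg}$, and volumes of balls converge. The potentials are
uniformly proper \cite{CZ, LLW}. By Theorems A and B of \cite{HZ}, $Y$
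is a polarized Fano fibration whose smooth locus is $Y_{\rm reg}$, and
the limit K\"ahler form has bounded local potentials.

The argument below is modeled on Donaldson and Sun \cite{DS}. Index
weight spaces by $\lambda=\langle\alpha,\xi\rangle$, which determines
$\alpha$. A holomorphic section of $-mK$ of weight $\lambda$ is
algebraic, as one sees from its Taylor series at the vertex of the cone.
Give $-K$ the metric induced by the volume form $e^{-u}dv$. Its
curvature is $\omega$. Set $\|s\|^2=\int|s|^2e^{-u}dv$.

\begin{claim}\label{tight}
On $M_i$ and on $Y$, every $s\in R_{m,\lambda}$ has finite norm, and
\begin{equation}\label{moment}
\int u|s|^2e^{-u}dv\leq\frac{\lambda}{m+1}\|s\|^2.
\end{equation}
\end{claim}
\begin{proof}
By (\ref{soliton}), $\mathcal L_V(e^{-u}dv)=-ue^{-u}dv$. Hence
$$\operatorname{div}(|s|^2e^{-u}V)=(\lambda-(m+1)u)|s|^2e^{-u}.$$
For a nonincreasing cutoff function $\psi$, integration by parts gives
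$$\int\psi(u)((m+1)u-\lambda)|s|^2e^{-u}dv
=\int\psi'(u)|\nabla u|^2|s|^2e^{-u}dv\leq0.$$
Since $u$ is proper, both assertions follow as $\psi\to1$.

On $Y$ the integration by parts needs justification. There $|V|$ is
locally bounded, since $|\nabla u|^2\leq u+n$. So is $|s|$, since
$\omega$ has bounded potentials and pluriharmonic functions on the
regular part of a normal variety are locally bounded. Finally, the
codimension bound provides cutoffs $\chi$, vanishing near the singular
set, with $\chi\to1$ and $\int|\nabla\chi|^2\to0$ on bounded sets.
\end{proof}

For each $m$, choose homogeneous orthonormal bases $e_{i,j}$ of
$R_m(M_i)$, with weights $\lambda_j$ independent of $i$. Only finitely
many $\lambda_j$ lie below any given bound.

\begin{claim}\label{basis}
Along a subsequence, the $e_{i,j}$ converge smoothly on $Y_{\rm reg}$ to
an orthonormal basis $e_j$ of $R_m(Y)$, and $e_j$ has weight
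$\lambda_j$.
\end{claim}
\begin{proof}
We have $\triangle|s|^2\geq-mn|s|^2$ for holomorphic $s$. The Sobolev
inequality of \cite{LW} is uniform on $\{u_i\leq r\}$, since the entropy
is bounded and the scalar curvature is at most $u_i+n$. Moser iteration
then bounds $|e_{i,j}|$ on this set independently of $i$. So limits
$e_j$ exist, and by volume convergence no mass concentrates at the
singular set. By (\ref{moment}), no mass escapes to infinity. Thus the
$e_j$ are orthonormal. They lie in $R_m(Y)$ by normality.

Let $\sigma$ be a smooth section of $-mK$ with compact support in
$Y_{\rm reg}$. Transplant it to sections $\sigma_i$ on $M_i$. Fourier
expansion under the compact torus shows that the $e_{i,j}$ span the
Hilbert space of $L^2$ holomorphic sections. H\"ormander's estimate
therefore gives
$$\|\sigma_i\|^2-\sum_j|\langle\sigma_i,e_{i,j}\rangle|^2
\leq\frac1{m+1}\|\bar\partial\sigma_i\|^2.$$
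The Killing field $\xi$ acts skew-symmetrically, so Bessel's inequality
gives
$\sum_j\lambda_j^2|\langle\sigma_i,e_{i,j}\rangle|^2\leq
C\|\mathcal L_\xi\sigma_i\|^2\leq C'$. The tails of the sums are thus
uniformly small, and in the limit
$$\|\sigma\|^2-\sum_j|\langle\sigma,e_j\rangle|^2
\leq\frac1{m+1}\|\bar\partial\sigma\|^2.$$
Given $s\in R_{m,\lambda}(Y)$, take $\sigma=\chi\psi(u)s$ with cutoffs
as in Claim \ref{tight}. By that claim, we can arrange $\sigma\to s$ and
$\bar\partial\sigma\to0$ in $L^2$. So $s$ lies in the closed span of the
$e_j$. It is orthogonal to those with $\lambda_j\neq\lambda$, hence it
is a combination of the finitely many others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Only the algebraic convergence remains. By Claim \ref{basis}, $Y$ has
the same data $(T,\xi,h)$ as the $M_i$. Choose finitely many weight
spaces which generate $R(Y)$ and all the $R(M_i)$. The orthonormal bases
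define surjections from one polynomial ring onto these rings. In each
weight, the matrices of the surjections onto $R(M_i)$ converge to the
matrix of the surjection onto $R(Y)$, because the sections converge on
$Y_{\rm reg}$. The ranks are constant, so the kernels converge.
\end{proof}

\section{On singular K-semistable Fano fibrations}

In this section we finish the proof of Theorem \ref{t2}. The first step
is to detect K-semistability by a single local volume.

\begin{proposition}\label{gap}
In dimension $n$, the invariant $w_\infty$ takes only finitely many
values in $[\epsilon,\infty)$ for each $\epsilon>0$. Consequently, for
each $w>0$ there is $N$ such that, whenever $W(X,\xi)=w$,
\begin{equation}\label{criterion}
(X,\xi)\text{ is K-semistable}\iff w_N(X)\geq w.
\end{equation}
\end{proposition}
\begin{proof}
Suppose $w_\infty(X)\geq\epsilon$, and take $(X_N,\zeta_N)$ from Lemma
\ref{key}. Then
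$$\epsilon\leq w_N(X_N)\leq w_{n+1}(X_N),\qquad
W(X_N,\zeta_N)\leq w_N(X_N).$$
By Lemma \ref{compare}, Proposition \ref{types} applies to $X_N$ with
$\Lambda=1+\epsilon_{n+1}$. So the $X_N$ have finitely many types
$(T',h)$, from a list depending only on $n$ and $\epsilon$. Let $w(h)$
be the infimum of $W$ on the Reeb cone of $T'$. For the type of $X_N$,
$$w(h)\leq w_N(X)=w_N(X_N)\leq(1+\epsilon_N)w_\infty(X_N)
\leq(1+\epsilon_N)w(h).$$
Some type occurs for infinitely many $N$, and then $w_\infty(X)=w(h)$.

Now choose $N$ so that $w_\infty$ has no value in
$[w/(1+\epsilon_N),w)$. Since $w_\infty(X)\leq w$, the criterion follows
from (\ref{kss}) and (\ref{sandwich}).
\end{proof}

Theorem \ref{t2}(2) follows from (\ref{criterion}) and Theorem
\ref{known}(d).

Next, let $\mathcal R^\circ$ be a family of anticanonical rings over a
punctured smooth curve $B^\circ=B\setminus\{0\}$. A \emph{limit} is the
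special fiber of an equivariant extension of the family across $0$,
after a finite base change. We shrink $B$ freely. The next lemma adapts
the argument of Li and Xu \cite{LX1}.

\begin{lemma}\label{klt}
The family has a klt limit.
\end{lemma}
\begin{proof}
Choose a primitive integral Reeb vector $\rho$, and let
$\mathcal V^\circ\to B^\circ$ be the $\Proj$ for this grading. By
\cite{Ko}, we can write
$\mathcal R^\circ=\bigoplus_jH^0(\mathcal V^\circ,\lfloor jD\rfloor)z^j$
with $D$ a $\Q$-divisor and $z$ a rational $\hT$-eigenfunction. If
$\Delta$ is the orbifold boundary of $D$, then
$(\mathcal V^\circ,\Delta)$ is klt and $-(K+\Delta)\sim_\Q aD$, where
$a=A(\wt_\rho)>0$.

Take an equivariant projective model over $B$ on which $aD$ extends to
an ample class, and an equivariant log resolution $\mathcal V_1$ of it.
Subtracting a small exceptional divisor from the pullback gives an ample
class on $\mathcal V_1$. Let $\Gamma$ be a general effective
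$\Q$-divisor in that class. There is then a divisor
$\Theta\sim_\Q-K_{\mathcal V_1}$ with simple normal crossing support.
Its horizontal part is $\Delta+\Gamma$ plus exceptional divisors, with
all coefficients less than $1$. Perturb the ample class by a vertical
divisor, and add a multiple of the central fiber to $\Theta$. We may
thus assume that one vertical component $F$ has coefficient $1$ and all
others have smaller coefficients.

Choose $\Xi\geq0$, supported exactly on the horizontal exceptional
divisors and the vertical components other than $F$, so that their
coefficients in $\Theta+\Xi$ lie in $(0,1)$. The pair
$(\mathcal V_1,\Theta+\Xi)$ is plt with big boundary, and it becomes klt
on subtracting a small multiple of the central fiber. By \cite{BCHM} it
has a minimal model over $B$. Since $K+\Theta+\Xi\sim_\Q\Xi$, only
components of $\Xi$ are contracted. The horizontal ones are contracted
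because they are exceptional over $\mathcal V^\circ$. The vertical ones
are then contracted by Zariski's lemma.

The resulting model is of Fano type over $B$. Let $\mathcal V$ be its
ample model for $\Gamma\sim_\Q-(K+\Delta)$. Then $\mathcal V$ extends
$\mathcal V^\circ$, and its central fiber is supported on $F$. The pair
$(\mathcal V,\Delta+\Gamma+F)$ is crepant to the minimal model, so
$(\mathcal V,\Delta+F)$ is plt. Make a normalized base change of degree
equal to the multiplicity of $F$. This is \'etale in codimension one, so
the pair stays plt. The fiber becomes reduced, and it is normal and
connected, hence irreducible.

Extend $D$ by taking its closure, and put
$\mathcal R=\bigoplus_jH^0(\mathcal V,\lfloor jD\rfloor)z^j$. We still
have $aD\sim_\Q-(K+\Delta)$. The group $\hT$ preserves $\mathcal R$,
because it preserves $\ord_F$. By the discrepancy formula for cones
\cite{Ko}, $\Spec\mathcal R$ with its central fiber is a plt pair. So
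that fiber is klt.
\end{proof}

We now improve the limit by a version of Langton's method. For Fano
varieties and Fano cones this method was developed in \cite{BHLX, Od1}.
We need an equivariant form which also covers unstable cones.

\begin{proposition}\label{langton}
Suppose a $G$-equivariant family of Gorenstein klt cones over $B^\circ$
has a klt limit, and all its fibers have $\hvol\geq c$. Then it has a
klt limit with $\hvol\geq c$. Here limits are $G$-equivariant.
\end{proposition}
\begin{proof}
Let $S$ be a klt limit, and let $E$ be a finite sum of $\hT$-weight
spaces which generates $S$. After base change, the extended family gives
a map $b\mapsto x(b)\in\HH$, with $x=x(0)$ corresponding to $S$. Let
$\mathcal Z$ be the set of limit points of the orbits $L\cdot x(b)$ as
$b\to0$, $b\neq0$. It is closed and $L$-invariant. By curve selection,
every point of $\mathcal Z$ is a limit of the family. Taking $E$ large,
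we see that the stable degeneration of a klt limit is again a limit.

For a cone $S$ with minimizer $v$, normalized by $A(v)=1$, put
$$\kappa(S)=\int_0^\infty\dim(S/\{v\geq\lambda\})\,e^{-\lambda}d\lambda.$$
Stable degeneration preserves both $\hvol$ and $\kappa$. For a cone
whose minimizer is a Reeb vector, both are determined by the Hilbert
function. By Theorem \ref{known}(c), the pair $(\hvol,\kappa)$ therefore
takes finitely many values when $\hvol$ is bounded away from zero.
Choose a klt limit $S$ which maximizes this pair lexicographically. We
may assume that its minimizer is $\wt_\zeta$, where $\zeta$ commutes
with $G$ and $A(\wt_\zeta)=1$. Suppose that $\hvol(S)<c$.

The torus $T'\subset L$ generated by $\zeta$ fixes $x$. Embed $\HH$
equivariantly in a projective space. Choose there a $T'$-invariant
affine linear slice $\Sigma$ through $x$, complementary to the tangent
space of $L\cdot x$. Then $x$ is isolated in $\Sigma\cap L\cdot x$, and
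there are $b_i\to0$, $b_i\neq0$, and $y_i\in\Sigma\cap L\cdot x(b_i)$
with $y_i\to x$. With $x$ as origin, split
$\Sigma=\Sigma^-\oplus\Sigma^0\oplus\Sigma^+$ into the contracted, fixed
and expanded subspaces of the flow $\varphi_t$ of $\zeta$.

If $y_i^+=0$, then $\varphi_ty_i\to y_i^0$ as $t\to+\infty$. For large
$i$, the ring of $y_i^0$ is klt and has the same $T'$-Hilbert function
as $S$. By Theorem \ref{known}(a), the fiber over $b_i$ then has a
valuation of normalized volume $\hvol(S)<c$, which is impossible.

So $y_i^+\neq0$ for large $i$. Choose $t_i>0$ with
$|\varphi_{t_i}y_i^+|=1$. A subsequence of $\varphi_{t_i}y_i$ converges
to a point $y\in\Sigma^+\cap\mathcal Z$ with $y\neq x$. We have
$\varphi_ty\to x$ as $t\to-\infty$. Hence the ring $Q$ of $y$ is a klt
limit, and $y\notin L\cdot x$.

We will reach a contradiction by showing that $Q\cong S$. Let
$Q_{\leq\lambda}$ be the image of the polynomials of $\zeta$-degree at
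most $\lambda$. This increasing filtration has graded ring $S$. Let $v$
be the minimizer of $Q$ with $A(v)=1$, and put
$\mathfrak a_\lambda=\{v\geq\lambda\}$. Let $\mathfrak b_\lambda\subset S$
be the ideal of highest degree parts of $\mathfrak a_\lambda$. The two
ideals have equal colength, and
$\mathfrak b_\lambda\mathfrak b_{\lambda'}\subset\mathfrak b_{\lambda+\lambda'}$.
Each $\mathfrak b_\lambda$ is a flat limit of $\mathfrak a_\lambda$, so
by semicontinuity
$$\lct(\mathfrak b_\bullet)\leq\lct(\mathfrak a_\bullet)\leq A(v)=1.$$
By Theorem \ref{known}(e), there is a valuation $v'$ on $S$ with
$A(v')=1$ and $v'(\mathfrak b_\lambda)\geq\lambda$ for all $\lambda$.
Then
$$\hvol(S)\leq\vol(v')\leq\vol(v)=\hvol(Q)\leq\hvol(S),$$
where the last inequality is the choice of $S$. So equality holds, and
$v'=\wt_\zeta$ by uniqueness of the minimizer.

It follows that $\mathfrak a_\lambda\cap Q_{<\lambda}=0$, and so
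$$\dim Q/\mathfrak a_\lambda\geq\dim Q_{<\lambda}=\dim S_{<\lambda}.$$
Since $\kappa(Q)\leq\kappa(S)$ and both sides are left continuous,
equality holds for every $\lambda$. Thus
$Q=Q_{<\lambda}\oplus\mathfrak a_\lambda$. The subspaces
$Q_{\leq\lambda}\cap\mathfrak a_\lambda$ then form a $G$-invariant
grading of the ring $Q$, and they identify it with $S$. Finally, $E$
maps isomorphically onto the corresponding weight spaces of $Q$, as this
condition is open and $L$-invariant. So the isomorphism $Q\cong S$ comes
from $L$, contradicting $y\notin L\cdot x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For (3), let $w$ be the weighted volume of the fibers, and take
$N=n+k+1$ from Proposition \ref{gap}. By Lemma \ref{klt}, the family
$R(X_b\times\PP^k)$ has a $G$-equivariant klt limit. By Proposition
\ref{langton}, it has one with $\hvol\geq c_Nw$. By Lemma \ref{product},
this limit is $R(X_0\times\PP^k)$ for a limit $X_0$ of the $X_b$. Then
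$W(X_0,\xi)=w\leq w_N(X_0)$, so $(X_0,\xi)$ is K-semistable by
(\ref{criterion}).

It remains to prove the statement about sequences. The condition is
necessary, because $W$ is determined by $(T,\xi,h)$. For sufficiency, by
(1) we may assume that $(T,\xi,h)$ is fixed. By (1) again, one sum $E$
of weight spaces generates all K-semistable rings with these data. Take
$G=\hT$, and let $U\subset\HH$ be the set of these rings, with $E$
mapping injectively. It is Zariski open by Lemma \ref{family} and (2),
and its $L$-orbits are the isomorphism classes. We must show that some
compact subset of $U$ meets every orbit.

Assume $U\neq\HH$, fix a semialgebraic metric on $\HH$, and put
$$\delta(x)=\sup_{g\in L}\dist(gx,\HH\setminus U),\qquad x\in U.$$
This is a positive semialgebraic function. If its infimum were zero,
there would be a semialgebraic arc $x(s)$ in $U$ with
$\delta(x(s))\to0$ as $s\to0$. The coordinates of the arc are algebraic
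functions of $s$, so it lies on a complex algebraic curve. Apply (3) to
the normalization of this curve at the endpoint of the arc. It follows
that for small $s$ the orbit of $x(s)$ meets a fixed compact subset of
$U$. Then $\delta(x(s))$ is bounded away from zero, a contradiction.
Hence $\inf\delta>0$, and every orbit meets the compact set
$\{\dist(\cdot,\HH\setminus U)\geq\frac12\inf\delta\}$.
\end{proof}

We close with two remarks on what has not been proved.

\begin{remark}
Sun and Zhang \cite[\S6.3]{SZ} conjecture that the K-polystable
fibrations with $W\geq\epsilon$ have a projective moduli space. Theorem
\ref{t2} gives boundedness, openness and the existence of limits. We do
not prove separatedness or projectivity.
\end{remark}

\begin{remark}
Theorem \ref{t2} is algebraic. It does not assert that the fibrations in
it carry soliton metrics, nor that singular soliton metrics converge in
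the Gromov-Hausdorff sense.
\end{remark}

\end{document}
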